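\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\can}{\omega_{\mathrm{can}}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\lra}{\longrightarrow}

\title{The stable homology of spaces of Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the space of embedded Lagrangian surfaces in a symplectic $4$-manifold, in the limit where infinitely many small non-orientable handles are added. For surfaces whose complement has no superfluous fundamental group, we prove that scanning identifies its integral homology with that of a space of sections of a bundle of Thom spaces.

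This is a Madsen--Weiss theorem for Lagrangian embeddings. On the way we prove a parametric $h$-principle for stabilised Lagrangian surfaces, together with a version for Hamiltonian isotopy.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected symplectic $4$-manifold with boundary. Nothing is assumed about its fundamental group or about the convexity of $\partial M$. Fix a \emph{boundary condition}, that is, a Lagrangian surface $\delta$ in a collar of $\partial M$ which meets $\partial M$ transversely in a non-empty link. This paper concerns the space $\cL(M;\delta)$ of compact connected embedded Lagrangian surfaces in $M$, unparametrised and possibly non-orientable, that coincide with $\delta$ near $\partial M$. One basic example is $(D^4,D^2)$. Another is the complement of a Darboux ball in a closed manifold, which gives the closed Lagrangians crossing that ball in a fixed flat disc.

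The genus of a Lagrangian surface can be raised inside any small ball centred on it: create two double points by a finger move and remove them by Lagrangian surgery \cite{Gi,Po,Ev}. This replaces a flat disc by a surface $K$ with four cross-caps. Doing so on $\delta$, in a sequence of balls converging to a point of $\partial M$, produces a direct system whose colimit we call $\cL_\infty(M;\delta)$; see Section \ref{ss:stab}.

We call a surface $W\subset M$ \emph{taut} if it is connected and the fundamental group of its normal circle bundle surjects onto $\pi_1(M\setminus W)$. For simply-connected $M$ the second condition says that $\pi_1(M\setminus W)$ is cyclic. The taut surfaces make up a union of path components $\cL^t_\infty(M;\delta)\subset\cL_\infty(M;\delta)$.

For a symplectic vector space $E$ with Lagrangian Grassmannian $\Lambda(E)$ and tautological bundle $\gamma$, put
\[\cS(E):=\mathrm{Th}(\gamma^\perp\to\Lambda(E)).\]
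Its points are the affine Lagrangian planes of $E$ and a point $\infty$. Once a metric is chosen, a Lagrangian $L\subset M$ determines a section of the bundle $\cS(TM)\to M$. Outside a thin tubular neighbourhood of $L$ its value is $\infty$. Inside, it is the tangent plane at the nearest point of $L$, displaced towards that point by an amount which grows to infinity at the edge of the neighbourhood. Write $\Gamma(M;\delta)$ for the space of sections whose boundary values are those given by $\delta$. Adding a handle changes this construction by a self-equivalence of $\Gamma(M;\delta)$, so there is a \emph{scanning map} $\cL_\infty(M;\delta)\to\Gamma(M;\delta)$.

\begin{theorem}\label{thm:main}
For every $(M,\omega)$ and $\delta$ as above, the scanning map
\[\cL^t_\infty(M;\delta)\lra\Gamma(M;\delta)\]
induces an isomorphism on integral homology in all degrees.
\end{theorem}

The models for this statement are the theorems of McDuff \cite{McD} and of Madsen and Weiss \cite{MW}, and above all that of Cantero and Randal-Williams \cite{CRW} on oriented surfaces in simply-connected manifolds of dimension at least $5$. Kastenholz \cite{Ka} proved homological stability with tangential structures in the same dimensions. Two new difficulties appear here. Surfaces in dimension $4$ can be knotted, and the general position arguments of those papers are not available. Moreover, being Lagrangian is a closed condition, and embedded Lagrangians do not satisfy the $h$-principle (see for instance \cite{Se}). Earlier information on spaces of Lagrangian surfaces comes mostly from holomorphic curves and concerns low genus, as in \cite{EP,Hi}.

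Eliashberg and Polterovich \cite{EP} proved that a Lagrangian plane in $\R^4$ which is flat at infinity is unknotted. In large genus the same local problem has a great deal of topology.

\begin{corollary}\label{cor:ball}
Each component of $\cL^t_\infty(D^4;D^2)$ has the integral homology of $\Omega^4_0\cS(\R^4)$ and the rational cohomology of $\Omega^4_0(S^4\vee S^5)$. The latter is a free graded-commutative algebra with generators in degrees $1,3,4,7,8,10,\dots$, whose number grows exponentially.

For every $k$ and all sufficiently large $n$, the space of closed connected Lagrangian surfaces of Euler characteristic $-4n$ in $\R^4$ has a component whose homology surjects onto that of $\Omega_0^4\cS(\R^4)$ in degrees at most $k$.
\end{corollary}

\begin{remark}
Unlike the theorem of \cite{CRW}, Theorem \ref{thm:main} is a statement about the limit only. We do not obtain a range of degrees in which it holds at finite genus.
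\end{remark}

The proof has a symplectic half and a topological half. They meet in the space $\cF_\infty(M;\delta)$ of \emph{formal Lagrangians}: smooth surfaces with a homotopy from their tangent planes to Lagrangian planes, stabilised in the same way.

\subsection{Flexibility}

The symplectic half needs no tautness assumption.

\begin{theorem}\label{thm:flex}
The inclusion $\cL_\infty(M;\delta)\to\cF_\infty(M;\delta)$ is a weak homotopy equivalence.
\end{theorem}

There is also a Hamiltonian version, which is not needed for Theorem \ref{thm:main}. In Section \ref{ss:ham} we deform two copies of $K$ to a Lagrangian $K'$. Let $\cL'_\infty$ be the colimit formed with $K'$ in place of $K$, and let $\cH'_\infty$ have the same points but only Hamiltonian families. A point $L$ of either space is a surface of infinite genus in $\inte M$.

\begin{theorem}\label{thm:ham}
Flux is a weak equivalence from the homotopy fibre of $\cH'_\infty\to\cL'_\infty$ over $L$ to the discrete set $H^1_c(L;\R)$.
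\end{theorem}

Thus the ends of a Lagrangian isotopy of total flux zero become Hamiltonian isotopic after finitely many stabilisations. Without stabilisation this fails for the Clifford and Chekanov tori; see \cite[Section 6]{BCL}.

\subsubsection{Remarks on the proof of Theorem \ref{thm:flex}}

Convex integration makes a family of formal Lagrangians totally real, and the remaining task is to get rid of the form $\omega|_W$. A $C^0$-small translation in a twisted cotangent bundle concentrates this form in many small discs. A copy of $K$ can absorb a little area because $H^2_c(K;\R)=0$, so we send one to each disc.

That stabilisation can turn totally real surfaces into Lagrangian ones was shown by Dimitroglou Rizell \cite{DR} for a single concordance, by stabilising its Legendrian boundary. Our normal form is a variant of his. Related flexibility results are those of Fuchs and Tabachnikov \cite{FT} and, in higher dimensions, Eliashberg and Murphy \cite{EMu}. Non-orientable Lagrangians in every mod $2$ homology class are constructed in \cite{DHL}, and knotted ones in \cite{DRL}.

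\subsection{Stable homology}

The topological half does not use $d\omega=0$.

\begin{theorem}\label{thm:formal}
The scanning map $\cF^t_\infty(M;\delta)\to\Gamma(M;\delta)$ induces an isomorphism on integral homology.
\end{theorem}

Tautness is a property of the underlying smooth surface, so Theorems \ref{thm:flex} and \ref{thm:formal} together give Theorem \ref{thm:main}.

\subsubsection{Remarks on the proof of Theorem \ref{thm:formal}}

We use the scheme of \cite{CRW}: attach a tail to $M$, apply the $h$-principle of \cite{RW}, perform parametrised surgery as in \cite{GMTW,GRW2}, and finish by group completion. The surgery must now also simplify the fundamental group of the complement. It does so by adding tubes, a familiar device for individual surfaces \cite{BS}.

Group completion requires a substitute for Harer stability. As in \cite{GRW3}, it is enough to know that gluing on a cobordism is an isomorphism on \emph{stable} homology. The resolutions of \cite{CRW} use disjoint embedded discs, which general position does not supply in dimension $4$. We argue with arcs instead. We compare the operators that insert one and the same handle at two different places, and show that the $(2k+1)$st power of their difference vanishes on stable homology of degree $k$. The only geometric inputs are that the possible places form a connected space and that collisions between them have codimension two.

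\section{Formal Lagrangians and stabilisation maps}

\subsection{Formal structures}

Spaces of surfaces are specified by their smooth families. A family of surfaces in $U$ over a manifold $P$ is a submanifold of $P\times U$, closed as a subset, which submerses to $P$ with $2$-dimensional fibres. Conditions imposed near a subset hold locally uniformly in $P$. The space is the realisation of the simplicial set of families over simplices. It has the weak homotopy type of the $C^\infty$ topology for compact surfaces, and of the topology of \cite{GRW1} in general.

\begin{definition}
Let $\omega$ be a non-degenerate $2$-form on a $4$-manifold $U$. A \emph{formal structure} on a surface $W\subset U$ is a path $\omega_t$ of non-degenerate skew forms on $TU|_W$ with $\omega_0=\omega$ and $\omega_1|_{TW}=0$. A surface with a formal structure is a \emph{formal Lagrangian}. A Lagrangian carries the constant path.
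\end{definition}

A formal structure is a lift of the Gauss map along the fibration $B\to\mathrm{Gr}_2(TU)$ whose points are pairs of a plane and such a path. Lifting paths of forms to $GL_4(\R)$ shows that $\Lambda(TU)\to B$ is a homotopy equivalence over $U$, so the definition agrees with the description in the introduction. The non-degenerate forms on $\R^4$ inducing a given orientation have the homotopy type of $S^2$, and those vanishing on a given plane correspond to an equator. Hence the fibre $F$ of $B\to\mathrm{Gr}_2(TU)$ is path connected. It follows that \emph{formal structures extend over $1$-cells, and $\pi_1F$ acts transitively on the homotopy classes of extensions over a $1$-cell}.

\subsection{The handle}

Give $T^*\R^2$ coordinates $(q,p)$ and the form $\can=d(p\,dq)$. Choose compactly supported functions $g,\chi\colon\R\to\R$ such that $g'-1$ has exactly two zeros, both simple, and $\chi=1$ near $0$. For small $\epsilon>0$ put
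\[f_0=\tfrac12q_2^2+\epsilon q_1,\qquad f_1=f_0-\epsilon\chi(q_2)g(q_1).\]
Then $f_0$ has no critical points, and $f_1$ has two, of indices $0$ and $1$. Let $S$ be the union of the zero section and the graph of $df_0$. Let $S'$ be obtained from the union of the zero section and the graph of $df_1$ by small Lagrangian surgeries \cite{Po} at its two double points. In a Darboux chart where the sheets are $\{p=0\}$ and $\{q=0\}$, with $q,p\in\mathbb C$, such a surgery inserts the neck $\{q\bar p=\eta\}$, suitably cut off. We restrict $S$ and $S'$ to a large box $V=I\times D^3$, with first coordinate $q_1$, near whose boundary they agree. We use three properties.

\begin{itemize}
\item[(H1)] $S$ is the product of $I$ with a pair of skew lines. Their common perpendicular in the level $q_1=0$ is called the \emph{core}. The pair $(V,S)$ can be isotoped through self-embeddings into any neighbourhood of the core.

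\item[(H2)] Up to isotopy, $q_1|_{S'}$ has four critical points, all saddles, and the lowest attaches a band along the common perpendicular. Indeed, before surgery the levels show one line passing through the other and back. On a neck, $q_1$ is approximately the real part of a linear function of $(q,\bar p)$ which is non-zero on both sheets. This has two saddles, and turns a crossing change into the passage through a smoothing of the crossing.

\item[(H3)] A loop $\kappa\subset S'$ crossing each neck once has Maslov index $\pm1$. Indeed, at a critical point of index $i$, the tangent planes along an arc across the neck and the graphs of $t\,\mathrm{Hess}f_1$, $0\le t\le 1$, together form a loop of Maslov index $\pm(i-1)$. In particular $S'$ is connected and non-orientable.
\end{itemize}

\subsection{Sites}\label{ss:sites}

\begin{definition}
A \emph{site} on a formal Lagrangian $W\subset M$ consists of an embedding $e\colon V\to\inte M$ with $e^{-1}(W)=S$ and a path $(\omega^\tau,\ell^\tau,\ell'^\tau)$, $\tau\in[0,1]$, such that
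\begin{enumerate}
\item $\omega^\tau$ is a non-degenerate form on $V$, and $\ell^\tau$, $\ell'^\tau$ are formal structures on $S$, $S'$ with respect to $\omega^\tau$ which agree near $\partial V$;
\item $(\omega^0,\ell^0)$ is pulled back along $e$;
\item $\omega^1=\can$, and $\ell^1$ and $\ell'^1$ are constant.
\end{enumerate}
To \emph{modify} $W$ at the site is to replace $e(S)$ by $e(S')$, with the structure $\ell'^0$.
\end{definition}

By homotopy lifting, forgetting $\ell'^\tau$ is a weak equivalence, and forgetting everything but $e$ is a fibration.

Recall that a critical point of index $i$ of a height function on a surface contributes a handle of index $i+1$ to its complement. In particular, without minima the fundamental group of the complement acquires no new generators.

\begin{lemma}\label{lem:taut}
A modification of a taut surface is taut.
\end{lemma}

\begin{proof}
The new surface is connected. As $e(V)$ is a neighbourhood of an arc, $M\setminus(W\cup e(V))$ has the same fundamental group as $M\setminus W$, and this is generated by loops in the normal circle bundle over $W\setminus e(V)$. By (H2) and van Kampen's theorem, gluing in $V\setminus S'$ adds no generators.
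\end{proof}

\subsection{Stabilisation maps}\label{ss:stab}

The conformally symplectic maps $(q_1,q_2,p_1,p_2)\mapsto(r^2q_1,rq_2,p_1,rp_2)$ preserve the two planes of $S$ and shrink $V$ towards a segment of the $p_1$-axis. Move the zero section $\R^2$ by a compactly supported Hamiltonian isotopy so that it agrees with $S$ near the two ends of the core and, by general position, misses the rest of this segment. For small $r$ this gives a conformally symplectic site on $\R^2$. The modified surface is the Lagrangian $K$. It is non-orientable and taut. We rescale it so that it differs from the zero section only over $\inte D^2$.

For an embedding $\phi\colon D^2\to\Sigma$ in a surface and $\lambda>0$, define
\[\phi^\lambda\colon T^*D^2\lra T^*\Sigma,\qquad(q,p)\longmapsto(\phi(q),\lambda\, p\circ d\phi^{-1}).\]
It pulls $\can$ back to $\lambda\can$. To \emph{insert} $\phi^\lambda(K)$ is to substitute it for the zero section over $\phi(D^2)$. Its distance from the zero section, or \emph{height}, is $O(\lambda\|d\phi^{-1}\|)$.

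Choose a collar in which $\delta$ is a product, and let $M_n$ be the complement of $\partial M\times[0,2^{-n})$. Let $\cL_n$ and $\cF_n$ be the spaces of connected Lagrangians and formal Lagrangians which agree with $\delta$ near $M\setminus\inte M_n$. Fix a Weinstein neighbourhood of $\delta$ and a half-plane chart of $\delta$ at a boundary point, compatible with the collar. In this chart take round discs $\phi_n=2^{-n}\phi_0$ lying in $\inte M_{n+1}\setminus M_n$, and put $\lambda_n=4^{-n}\lambda_0$ with $\lambda_0$ small. Inserting $\phi_n^{\lambda_n}(K)$ defines the \emph{stabilisation maps}
\[s\colon\cL_n\lra\cL_{n+1},\qquad s\colon\cF_n\lra\cF_{n+1}.\]
Their colimits are $\cL_\infty(M;\delta)$ and $\cF_\infty(M;\delta)$. By Lemma \ref{lem:taut} they preserve the taut subspaces, whose colimits carry the superscript $t$.

\begin{lemma}\label{lem:sites}
If $W$ is the stabilisation of a taut formal Lagrangian, then the space of sites on $W$ is path connected.
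\end{lemma}

\begin{proof}
Extend the formal structure of $W$ to a path of non-degenerate forms on $M$. Moving along it does not change the homotopy type of the space of sites, so we may assume that $\omega|_W=0$ and that the structure is constant. Likewise we may take each $\omega^\tau$ to vanish on $S$, with $\ell^\tau$ constant.

By (H1) and uniqueness of tubular neighbourhoods, $e$ is determined up to contractible choice by its core $\zeta$ and the frame $De$ along $\zeta$. Lifting $\omega^\tau$ to the general linear group converts it into a homotopy from $De$ to a symplectic frame $\psi$, through frames that take $TS$ to $TW$ at both ends of $\zeta$.

Let $E$ be the symplectic frame bundle of $M\setminus W$. For each end of the core, let $E_\pm$ be the space of symplectic frames at points of $W$ which take the tangent plane of $S$ at that end to $TW$. Pushing off $W$ in the direction of the core maps $E_\pm$ to $E$, and a site gives a path in $E$ from $E_-$ to $E_+$. Sites giving homotopic paths lie in the same component. For a one-parameter family of arcs can be made embedded by general position, and the only further datum is a homotopy from $\psi(\partial_{p_1})$ to $\dot\zeta$ through non-zero vectors, prescribed at the ends. This exists and is unique up to homotopy because $S^3$ is $2$-connected.

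Each $E_\pm$ is homotopy equivalent to the frame bundle of $W$, which is connected as $W$ is non-orientable. So it is enough to show that $\pi_1E_-\to\pi_1E$ is onto. There is an exact sequence
\[\Z=\pi_1Sp_4(\R)\lra\pi_1E\lra\pi_1(M\setminus W)\lra1,\]
and a loop in the normal circle bundle lifts to $E_-$ if it preserves the orientation of $W$. In the ball containing $K$, the fundamental group of the complement is generated by a meridian. Hence the loop $\kappa$ of (H3) has a lift $\tilde\kappa$ to the normal circle bundle which is null-homotopic in that complement. It reverses orientation. By tautness, and multiplying by $\tilde\kappa$ when necessary, $\pi_1E_-$ surjects onto $\pi_1(M\setminus W)$. Finally, a lift of $\tilde\kappa^2$ to $E_-$ has Maslov index $\pm2$, so it maps to a generator of $\pi_1Sp_4(\R)$.
\end{proof}

\section{Flexibility for stabilised Lagrangian surfaces}

This section contains the proofs of Theorems \ref{thm:flex} and \ref{thm:ham}. We write $\pi$ for the projection of a cotangent bundle. For any $2$-form $\beta$ on a surface, $\can+\pi^*\beta$ is symplectic. Fibrewise translation by a $1$-form $\alpha$ pulls it back to $\can+\pi^*(\beta+d\alpha)$. Fix a $2$-form $b$ of integral $1$ supported in $\inte D^2$.

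\subsection{Absorbing area}

\begin{lemma}\label{lem:absorb}
There is a smooth family of surfaces $K_a$, for $|a|\le a_0$, such that $K_0=K$, each $K_a$ is Lagrangian for $\can+a\pi^*b$, and all agree with the zero section outside a fixed compact subset of $T^*\inte D^2$.
\end{lemma}

\begin{proof}
The part of $K$ over $\inte D^2$ is connected and non-orientable, so its group $H^2_c(-;\R)$ vanishes. Thus $\pi^*b|_K=d\alpha|_K$ for a compactly supported $1$-form $\alpha$ on $T^*\inte D^2$, and $K$ is Lagrangian for $\can+a\pi^*b-a\,d\alpha$. For small $a$ the forms $\can+a\pi^*b-ta\,d\alpha$, $0\le t\le1$, are symplectic. Apply Moser's method.
\end{proof}

\begin{lemma}\label{lem:concentrate}
Let $\Sigma_0$ be a compact subset of the interior of a Riemannian surface $\Sigma$. For every small $r>0$ there are finitely many disjoint discs $\psi_j\colon D^2\to\Sigma$ with $\|d\psi_j^{-1}\|=O(1/r)$, and for $2$-forms $\beta$ supported in $\Sigma_0$ a decomposition
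\[\beta=d\alpha+\sum_ja_j\,\psi_{j*}b,\qquad\|\alpha\|_{C^0}=O(r)\|\beta\|_{C^0},\quad|a_j|=O(r^2)\|\beta\|_{C^0}.\]
It depends linearly and smoothly on $\beta$, and all its terms are supported within $O(r)$ of $\Sigma_0$.
\end{lemma}

\begin{proof}
Take a maximal $3r$-separated set $\{y_j\}$ in $\Sigma_0$ and let $\psi_j(q)=\exp_{y_j}(rq)$ on the square $(-4,4)^2$. The unit discs have disjoint images, and the squares cover $\Sigma_0$ with multiplicity bounded independently of $r$. Let $\chi_j$ be a subordinate partition of unity. Then $\psi_j^*(\chi_j\beta)$ has norm $O(r^2)\|\beta\|$. Let $a_j$ be its integral. Integrating in one variable and then the other gives a compactly supported primitive $\alpha_j$ of $\psi_j^*(\chi_j\beta)-a_jb$, of norm $O(r^2)\|\beta\|$. Set $\alpha=\sum\psi_{j*}\alpha_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex}}

We use Gromov's $h$-principle for totally real embeddings in an almost complex manifold, in its parametric and relative form \cite[\S2.4.5]{Gr}, \cite[\S19.4]{EM}. It applies to a compact family of embeddings of a compact surface, with homotopies from their Gauss maps to fields of totally real planes. It deforms this family, through such data, to totally real embeddings with constant homotopies, and leaves it unchanged on a closed set near which it already has that form.

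Consider a family $(D^k,S^{k-1})\to(\cF_n,\cL_n)$ with $k\geq 0$. We must deform some stabilisation of it, as a map of pairs, into Lagrangians. After one stabilisation the surfaces are non-orientable. Parametrise them by embeddings $f_x\colon\Sigma\to M$, $x\in D^k$, which are independent of $x$ outside a compact set $\Sigma_0$ mapping into $\inte M_n$.

\emph{Step 1: totally real surfaces.} Choose a compatible almost complex structure $J$ for which $JT\delta$ is tangent to the fibres of the Weinstein neighbourhood. Every totally real plane $\Pi$ is uniquely of the form $\{v+JAv\mid v\in\Lambda\}$, with $\Lambda$ Lagrangian and $A$ a skew endomorphism of $\Lambda$ of norm less than $1$. Thus the totally real planes deformation retract to the Lagrangian ones, and $\Pi$ has a preferred Lagrangian complement $J\Lambda$. If $\mathrm{pr}$ is the projection to $\Pi$ along it, then
\begin{equation}\label{eq:tr}
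\omega_t=\omega-t\,\mathrm{pr}^*(\omega|_\Pi)
\end{equation}
is a path of non-degenerate forms. This defines a map from the totally real planes to $B$ over $\mathrm{Gr}_2(TM)$. It extends $\Lambda(TM)\to B$, so it is an equivalence. By Gromov's theorem we may therefore assume that every $f_x$ is totally real, with the formal structure \eqref{eq:tr}.

\emph{Step 2: a normal form.} Put $\beta_x=f_x^*\omega$ and $\Omega_{x,\tau}=\can+\tau\pi^*\beta_x$. The form $\beta_x$ is supported in $\Sigma_0$, and vanishes for $x\in S^{k-1}$. There is a unique isomorphism $T\Sigma\oplus T^*\Sigma\to f_x^*TM$ which extends $df_x$, takes $T^*\Sigma$ to the preferred complement, and pulls $\omega$ back to $\Omega_{x,1}$. By Moser's method with parameters it extends to embeddings
\[\Phi_x\colon D^*_\rho\Sigma\lra M,\qquad\Phi_x^*\omega=\Omega_{x,1},\]
of a disc bundle of some radius $\rho$. Enlarging $\Sigma_0$ slightly, they may be taken to agree with the chosen neighbourhood of $\delta$ outside $\Sigma_0$. (Near $\partial\Sigma$, where nothing will be changed, we enlarge $M$ a little.)

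If $\Sigma'\subset D^*_\rho\Sigma$ is Lagrangian for $\Omega_{x,\tau}$, give $\Phi_x(\Sigma')$ the formal structure defined by the linear path from $\Omega_{x,1}$ to $\Omega_{x,\tau}$. This path is constant if $\tau=1$ or $x\in S^{k-1}$. The given family is the case where $\tau=0$ and $\Sigma'$ is the zero section.

\emph{Step 3: distributing the handles.} Apply Lemma \ref{lem:concentrate} to write $\beta_x=d\alpha_x+\sum_{j=1}^ma_j(x)\psi_{j*}b$, and put $\lambda=r^{3/2}$. Uniformly in $x$,
\[\|\alpha_x\|=O(r),\qquad|a_j(x)|/\lambda=O(r^{1/2}),\qquad\lambda\|d\psi_j^{-1}\|=O(r^{1/2}).\]
Fix $r$ so small that $\|\alpha_x\|<\rho/2$, $|a_j(x)|/\lambda\le a_0$, and all $\psi_j^\lambda(K_a)$ have height less than $\rho/2$.

Stabilise $m$ times. As $\Sigma$ is connected and non-orientable, the discs $\phi_n,\dots,\phi_{n+m-1}$ can be isotoped to $\psi_1,\dots,\psi_m$ within $\inte M_{n+m}$. Flatten the $m$ new handles by scaling the fibres, carry them along this isotopy, and scale them back up to $\psi_j^\lambda(K)$. If they were made flat enough, the motion takes place in $D^*_\rho\Sigma$. It is an isotopy of $\can$-Lagrangians, so by Step 2 it gives a homotopy of maps of pairs.

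\emph{Step 4: absorbing $\beta_x$.} For $\tau\in[0,1]$ insert the surfaces $\psi_j^\lambda(K_{\tau a_j(x)/\lambda})$ in the zero section. The result is Lagrangian for $\can+\tau\pi^*(\beta_x-d\alpha_x)$. Its translate $\Sigma_{x,\tau}$ by $-\tau\alpha_x$ lies in $D^*_\rho\Sigma$ and is Lagrangian for $\Omega_{x,\tau}$. The homotopy $\Phi_x(\Sigma_{x,\tau})$ starts where Step 3 ended, is constant over $S^{k-1}$, and ends in $\cL_{n+m}$. \qed

\subsection{Proof of Theorem \ref{thm:ham}}\label{ss:ham}

The flux of a path $f_t\colon\Sigma\to M$ of Lagrangian embeddings, constant near $\partial\Sigma$, is $\int[f_t^*\iota_{\dot f_t}\omega]\,dt\in H^1_c(\inte\Sigma;\R)$. It depends only on the homotopy class of the path. A family is \emph{Hamiltonian} if all paths in it have zero flux.

Choose disjoint orientation-preserving discs $\psi_\pm\colon D^2\to\inte D^2$ and a compactly supported $1$-form $\alpha$ on $\inte D^2$ with $d\alpha=a_0(\psi_{+*}b-\psi_{-*}b)$. Insert $\psi_\pm^1(K_{\pm a_0})$ in the zero section and translate by $\alpha$. The result is a $\can$-Lagrangian, and this is $K'$.

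Suppose that $K'$ is inserted in an annulus $A=\R/\Z\times(-1,1)$, with angular coordinate $\vartheta$, so that $\psi_+$ and $\psi_-$ lie on opposite sides of a band around the central circle. Translating by the differential of a compactly supported function, which is a Hamiltonian isotopy, we can arrange that $\alpha=\pm a_0\,d\vartheta$ on the band. Rotating the upper half of the surface through the angle $u$ then gives a periodic family of Lagrangians $A_u$. The rotation has Hamiltonian $p_\vartheta$, which is $\pm a_0$ on the band and $0$ near the upper boundary. Hence the flux from $A_0$ to $A_u$ is $\pm a_0u\,\xi$, where $\xi$ is the pullback of the class dual to the central circle.

Let $\widetilde\cL_n\to\cL_n$ be the covering space with discrete fibre $H^1_c(\inte L;\R)$ over $L$, where transport along a path subtracts its flux. The space $\cH_n$ of Hamiltonian families maps to it by $L\mapsto(L,0)$. We must show that this becomes a weak equivalence in the colimit along $K'$.

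A map $(D^k,S^{k-1})\to(\widetilde\cL_n,\cH_n)$ gives Lagrangian embeddings $f_x\colon\Sigma\to M$ and classes $\sum_{i=1}^lu_i(x)\xi_i$. Here each $\xi_i$ is dual to a cooriented simple closed curve, and each $u_i$ vanishes on $S^{k-1}$. It is enough to remove $u_1\xi_1$ by a homotopy of maps of pairs, after stabilising, and then to repeat the process.

Choose Weinstein neighbourhoods $\Phi_x$ and an annulus $A$ around the first curve, and stabilise up to some stage $m+1$. The disc $\phi_m$ can be isotoped to a fixed disc in $A$, avoiding $\phi_n,\dots,\phi_{m-1}$ and keeping $\|d\phi^{-1}\|=O(2^m)$: slide it sideways in the chart, dilate it, and then follow a fixed isotopy. With $\lambda_m$ held constant this moves the last copy of $K'$ by a Hamiltonian isotopy, at height $O(2^{-m})$. The family $A_u$, with fibres scaled by $\lambda_m$, has height $O(4^{-m})$. For large $m$ both lie in the domain of the $\Phi_x$. Now let $u$ run from $0$ to $\pm u_1(x)/a_0\lambda_m$. This has flux $u_1(x)\xi_1$ and is constant over $S^{k-1}$, as required. \qed

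\section{A vanishing criterion for configuration spaces}

Here we isolate the dimension count which replaces the usual connectivity argument. Let $\mathbb H=[0,\infty)\times\R^{d-1}$. All spaces in this section are locally closed in a Euclidean space, dimension means covering dimension, and $H_c^*$ is sheaf cohomology with compact supports and integer coefficients. We use two facts from \cite{HW}. A map with fibres of dimension at most $j$ lowers dimension by at most $j$. A closed subset of dimension at most $d-2$ does not disconnect a $d$-manifold.

\begin{lemma}\label{lem:conf}
Let $\dim P\le p$. For $1\le i\le n$ let $Z_i\subset P\times\mathbb H$ be an open set whose fibres over $P$ are connected and meet $\partial\mathbb H$. For $i<j$ let $\Delta_{ij}\subset Z_i\times_PZ_j$ be a closed set whose projections to $Z_i$ and to $Z_j$ have fibres of dimension at most $d-2$. Put
\[Q=\{z\in Z_1\times_P\dots\times_PZ_n\mid(z_i,z_j)\notin\Delta_{ij}\text{ for all }i<j\}.\]
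Then $H_c^m(Q)=0$ for $m>p+nd-n/2$.
\end{lemma}

\begin{proof}
We use deletion and contraction, inducting on $n$ and then on the number of non-empty $\Delta_{ij}$. Suppose first that all are empty. A connected $d$-manifold with non-empty boundary has $H^d_c=0$, so the fibres of $Q\to P$ have $H^m_c=0$ for $m>n(d-1)$. The Leray spectral sequence with compact supports gives $H_c^m(Q)=0$ for $m>p+nd-n$.

Now suppose that $\Delta_{12}\ne\emptyset$. Let $Q'$ be defined like $Q$ but without the condition on $(z_1,z_2)$, and let $Q''=Q'\setminus Q$. There is an exact sequence
\[H_c^{m-1}(Q'')\lra H_c^m(Q)\lra H_c^m(Q'),\]
whose last term vanishes in the stated range by induction. The space $Q''$ is again of the type considered, with $n-2$ factors and base $\Delta_{12}$, which has dimension at most $p+2d-2$. Its factors arise from $Z_3,\dots,Z_n$ by removing from each fibre a closed set of dimension at most $d-2$, so the fibres remain connected and still meet $\partial\mathbb H$. By induction the first term vanishes if
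\[m-1>(p+2d-2)+(n-2)d-(n-2)/2=p+nd-n/2-1.\qedhere\]
\end{proof}

\section{Stability under gluing of cobordisms}

From now on $\omega$ need only be non-degenerate. The spaces $\cF_n$ and $\Gamma(M;\delta)$, and scanning, change by weak equivalences when we add a collar or deform $\omega$ through non-degenerate forms vanishing on $\delta$. So we assume that $\omega$ is translation invariant in the collar. We regard $s$ as a self-map, which glues on a modified cylinder over a small ball in $\partial M$.

Fix another ball $N\subset\partial M$, disjoint from this one and meeting $\delta$ in an unknotted arc. An \emph{object} $c$ is a compact $1$-manifold in $N$ with a translation invariant formal structure on $c\times\R$, agreeing with $\delta$ near $\partial N$. Let $\cF(c)$ be the space of taut formal Lagrangians in $M$ with boundary condition $c$ over $N$ and $\delta$ elsewhere, and put
\[\mathsf H_k(c):=H_k(\cF(c);\Z)[s^{-1}].\]
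A \emph{cobordism} $C\colon c\leadsto c'$ is a formal Lagrangian in $N\times[0,1]$ with these ends, which is the cylinder on $\delta$ near $\partial N\times[0,1]$.

\begin{definition}
The cobordism $C$ is \emph{taut} if each of its components meets $c$ and $\pi_1(N\setminus c)\to\pi_1((N\times[0,1])\setminus C)$ is onto.
\end{definition}

A cobordism whose height function is Morse without minima is taut. By van Kampen's theorem, taut cobordisms are closed under composition, and gluing one on gives a map $\cF(c)\to\cF(c')$. This map commutes with $s$. The aim of the section is the following.

\begin{proposition}\label{prop:stability}
Every taut cobordism $C\colon c\leadsto c'$ induces an isomorphism $C_*\colon\mathsf H_*(c)\to\mathsf H_*(c')$.
\end{proposition}

\subsection{Moving the handle}

\begin{proposition}\label{prop:nil}
Let $T\colon c\leadsto c$ be the modification of $c\times[0,1]$ at a site. Then $(T_*-s_*)^{2k+1}=0$ on $\mathsf H_k(c)$. In particular $T_*$ is invertible.
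\end{proposition}

\begin{proof}
Put $n=2k+1$. Up to a power of $s$, a class in $\mathsf H_k(c)$ is the image of some $\xi\in H_k(P)$ under a family $W_x$ of stabilised surfaces. We may take $P$ to be the interior of a compact codimension zero submanifold of a Euclidean space, over which the family is defined.

Add $n$ collars to $M$ and extend $W_x$ cylindrically. In the $i$th collar there are two sites: $z_i^0$, which defines $s$, and $z_i^1$, which defines $T$. All $2n$ sites are disjoint. Let $\cZ\to P$ be the fibration of sites on $W_x$. Its fibres are connected by Lemma \ref{lem:sites}. Let $\cZ_n\to P$ consist of the $n$-tuples of sites with disjoint cores. For $J\subset\{1,\dots,n\}$ let $z_J\colon P\to\cZ_n$ choose $z_i^0$ for $i\in J$ and $z_i^1$ otherwise. We will prove that
\begin{equation}\label{eq:alt}
\sum_J(-1)^{|J|}(z_J)_*\xi=0\in H_k(\cZ_n).
\end{equation}
This suffices. By (H1), the tuples with disjoint images form a weakly equivalent subspace of $\cZ_n$. On that subspace we can modify at all $n$ sites, landing in $\cF(c)$ by Lemma \ref{lem:taut}. This takes the left side of \eqref{eq:alt} to $(T_*-s_*)^n$ of the given class.

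\emph{A finite-dimensional model.} We construct open sets $Z_i\subset P\times\mathbb H$ with connected fibres, and maps $\rho_i\colon Z_i\to\cZ$ over $P$, such that:
\begin{enumerate}
\item $\rho_i=z_i^0$ on $\partial Z_i$;
\item $z_i^0$ and $z_i^1$ lift to sections of $\partial Z_i$ and of $Z_i$ respectively;
\item if an embedded arc $\zeta$ meets $W_x$ only in its ends and misses the core of $z_i^0$, then the points of the fibre $Z_{i,x}$ whose core meets $\zeta$ form a set of dimension at most $d-2$.
\end{enumerate}
Cover $P$ by finitely many open sets $U_1,U_2,\dots$ over whose closures $z_i^0$ and $z_i^1$ are fibrewise homotopic. Let $Z_i'$ be the set of $(x,u,v)\in P\times[0,3)\times\R$ such that $u<1$, or $u>2$, or $x\in U_j$ and $j<v<j+1$ for some $j$. Each fibre is a ladder with at least one rung, hence connected. Map $Z'_i$ to $\cZ$ by $z_i^0$ for $u\le1$, by $z_i^1$ for $u\ge2$, and by the $j$th homotopy on the $j$th rung.

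Next choose vector fields $X_1,\dots,X_{d-2}$ on $M$, depending smoothly on $x$, which are tangent to $W_x$ and vanish near $\partial M$. Take enough of them to generate, near a compact set containing all the cores used, the module of vector fields tangent to $W_x$. Let $\varphi_w$ be the time-one flow of $\sum w_lX_l$. Generation is a $C^1$-open condition. So for $w$ in a small ball $O\subset\R^{d-2}$ and $y$ in that compact set, $w\mapsto\varphi_w(y)$ is a submersion to $W_x$ if $y\in W_x$, and to $M$ otherwise.

Put $Z_i=Z_i'\times O$. Define $\rho_i(x,u,v,w)$ by moving the site at $(x,u,v)$ with $\varphi_{uw/3}$, carrying its formal data along by homotopy lifting. Properties (1) and (2) are clear. For (3), the set in question lies in $u>0$. There, an end of the core equals an end of $\zeta$ in codimension $2$. The pairs consisting of a point of $Z_{i,x}$ and an interior point of its core lying on $\zeta$ form a manifold of dimension $d+1-3$. This proves (3).

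Finally, delete from $Z_i$ the points whose core meets that of some $z_j^0$ with $j\ne i$. By (3) the fibres stay connected, and (1)--(3) persist.

\emph{Proof of \eqref{eq:alt}.} Let $\Delta_{ij}$ be the set of pairs whose cores meet. Lemma \ref{lem:conf} applies, and the $\rho_i$ give a map $\rho\colon Q\to\cZ_n$. The space $Q$ is an orientable manifold with corners of dimension $\dim P+nd$. As $k<n/2$, Lefschetz duality gives
\[H_k(Q,\partial Q)\cong H_c^{\dim P+nd-k}(Q)=0.\]
The boundary $\partial Q$ is the union of the faces $\partial_iQ$ on which the $i$th coordinate lies in $\partial Z_i$. Let $r_i\colon Q\to Q$ replace the $i$th coordinate by the lift of $z_i^0$; this is allowed because of the points we deleted. The $r_i$ commute and preserve every face, and $\rho r_i=\rho$ on $\partial_iQ$. Hence the chain map
\[\rho_\#\prod_i(1-r_{i\#})\colon C_*(Q)\lra C_*(\cZ_n)\]
vanishes on $\sum_iC_*(\partial_iQ)$. The quotient by this subcomplex computes $H_*(Q,\partial Q)$, so the chain map is zero on $H_k$. Applying it to the image of $\xi$ under the lift of $(z_1^1,\dots,z_n^1)$ gives \eqref{eq:alt}.
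\end{proof}

\subsection{Proof of Proposition \ref{prop:stability}}

Formal structures can be carried along isotopies relative to the boundary, and isotopic cobordisms induce the same map. A cobordism without critical points is the trace of a path of boundary conditions, so it induces an equivalence. We suppress such cobordisms below.

\emph{Saddles.} Suppose $C$ has a single saddle, given by a band attached to $c$. Identify a neighbourhood of the band in $N$ with $D^3$, so that $c$ becomes the pair of skew lines and the band becomes the one in (H2). This can be done with either orientation. Multiplying by an interval gives an orientation-preserving embedding $e\colon(V,S)\to(N\times[0,1],c\times[0,1])$. It extends to a site, because $V$ and the two discs of $S$ are contractible and $F$ is connected. By (H2) the modified cylinder $T$ is smoothly isotopic to $C'\circ C$, where $C'$ has three saddles.

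We must arrange that $T$ induces the given formal structure on $C$. Up to homotopy $C$ is obtained from $c$ by attaching one $1$-cell, so the two structures differ by an element of $\pi_1F$. That $1$-cell enters $e(V)$ through one component of $\partial S$ and leaves through the other. Precede the path $\ell^\tau$ of the site by a loop which is constant on one disc of $S$ and represents a chosen element of $\pi_1F$ on the other. This inserts that element along a collar of one component of $\partial S'$, which the $1$-cell crosses once. A suitable choice removes the difference.

Thus $C'_*C_*=T_*$ is invertible by Proposition \ref{prop:nil}. So every single saddle induces an injection, and hence so does $C'$. As $C'_*$ is also onto, it is invertible, and so is $C_*$.

\emph{Maxima.} Suppose $C$ caps off a circle of $c$ by a disc. The rest of $c$ is non-empty, as it contains an arc. Join the circle to it by a band missing the interior of the disc. Read backwards, this band is a saddle $C''\colon c''\leadsto c$ which cancels the maximum. The formal structure of $c$ extends over $C''$, since only a $1$-cell is added. Then $C''_*$ and $C_*C''_*$ are invertible, so $C_*$ is. This proves the proposition for all cobordisms without minima.

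\emph{The general case.} Make the height function on $C$ Morse. From each minimum draw a descending arc to the vertical part of $C$ near $\partial N\times[0,1]$. By general position the arcs are disjoint and meet $C$ only in their ends. Attaching thin tubes along them trades each minimum for a saddle, and gives a surface $C^\sharp$ without minima.

As $C$ is taut, the arcs can be homotoped into an incoming collar, with their ends sliding on $C$ and their interiors avoiding it. By general position this homotopy can be taken to be an isotopy, ending with each arc in its own level. Hence $C^\sharp$ is isotopic to $C\circ T'$, where $T'$ is a cylinder with horizontal tubes. Any tube along a horizontal arc can be positioned with two saddles and no other critical points. So $T'$ has only saddles, and the formal structure on its outgoing end $c$ extends over it. Both $T'_*$ and $C_*T'_*=C^\sharp_*$ are invertible, and therefore so is $C_*$. \qed

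\section{Stable homology of the space of Lagrangian surfaces}

We now prove Theorem \ref{thm:formal} and Corollary \ref{cor:ball}, using one proposition whose proof occupies Section \ref{sec:surgery}.

\subsection{Adding a tail}

Put $M^+=M\cup(N\times[0,\infty))$ and $Y=N\times(0,\infty)$, and extend $\omega$ and $\delta$ by translation. Let $h$ be the height in the tail, with $h=0$ on $M$. For $X=M^+$ or $Y$, let $\Psi(X)$ be the space of all formal Lagrangians in $X$, not necessarily compact or connected, which agree with $\delta$ near $\partial X$. Let $\Gamma(X)$ be the space of sections of $\cS(TX)$ with the corresponding values on $\partial X$.

\begin{proposition}\label{prop:open}
Scanning is a weak equivalence $\Psi(X)\to\Gamma(X)$.
\end{proposition}

\begin{proof}
Consider the sheaf on $4$-manifolds of triples consisting of a non-degenerate $2$-form, a surface and a formal structure. It is invariant under diffeomorphisms. The sheaf of surfaces is microflexible \cite[\S5]{RW}. The other two data are sections of fibrations, and can be extended after the surface has been, so our sheaf is microflexible too.

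By Gromov's theorem \cite[\S\S2.2.1--2.2.2]{Gr}, such a sheaf is flexible along every subpolyhedron of positive codimension. Thus scanning is a weak equivalence on germs along the polyhedron, also relative to a subpolyhedron. Since $X$ is connected and non-compact, it can be isotoped through self-embeddings, fixed near $\partial X$, into any neighbourhood of a $3$-dimensional polyhedron containing $\partial X$. Hence scanning is a weak equivalence on $X$ relative to $\partial X$.

Both sides fibre over the space of non-degenerate forms. Passing to the fibres over $\omega$ identifies $\Psi(X)$ with a space of sections of the bundle whose fibre at $y$ is the space of formal Lagrangians in $(T_yX,\omega_y)$. This fibre is computed as in \cite[Theorem 3.22]{GRW1}. The surfaces missing the origin form a contractible open subspace. Those with a unique non-degenerate nearest point to the origin form an open subspace equivalent to $B_y\simeq\Lambda(T_yX)$. These subspaces cover, and their intersection is equivalent to the sphere bundle of $\gamma^\perp$. So the inclusion of $\cS(T_yX)$ in the fibre is a weak equivalence.
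\end{proof}

\subsection{Semi-simplicial models}

\begin{definition}
Let $D_p(X)$ be the space of tuples $(W,a_0,\dots,a_p)$, where $W\in\Psi(X)$ and $0<a_0<\dots<a_p$ are regular values of $h|_W$, such that
\begin{enumerate}
\item each $W\cap h^{-1}[a_i,a_{i+1}]$ is a taut cobordism;
\item if $X=M^+$, then $W\cap h^{-1}[0,a_0]$ is a taut surface.
\end{enumerate}
The $a_i$ have the discrete topology. Omitting them defines the face maps and an augmentation to $\Psi(X)$.
\end{definition}

\begin{proposition}\label{prop:surgery}
For $X=M^+$ and $X=Y$, the map $|D_\bullet(X)|\to\Psi(X)$ is a weak equivalence.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:formal}}

Consider the restriction $D_p(M^+)\to D_p(Y)$. Forgetting everything below the germ of $W$ at the level $a_0$ is a weak equivalence on $D_p(Y)$, by stretching. On $D_p(M^+)$ it is a fibration, by isotopy extension. Hence the homotopy fibre of the restriction over $(W,a_0,\dots,a_p)$ is $\cF(c)$, where $c$ is the level of $W$ at $a_0$. The face maps $d_i$ with $i>0$ induce equivalences of homotopy fibres, and $d_0$ glues on a taut cobordism.

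The map $s$ acts on $D_\bullet(M^+)$ over $D_\bullet(Y)$, as it takes place away from $N$. Form its telescope. By Proposition \ref{prop:stability}, all face maps now induce homology isomorphisms of homotopy fibres. For such a map of semi-simplicial spaces, the homotopy fibre over a vertex maps by a homology isomorphism to the homotopy fibre of the realisation \cite[Proposition 4]{MS}, \cite[Theorem 6.5]{ERW}.

Take a vertex given by the cylinder on $\delta\cap N$. The homotopy fibre over it is $\cF^t_\infty(M;\delta)$. By Propositions \ref{prop:open} and \ref{prop:surgery}, scanning identifies the homotopy fibre of the realisation with the telescope of the fibre of $\Gamma(M^+)\to\Gamma(Y)$. That fibre is $\Gamma(M;\delta)$. On it, $s$ attaches a fixed path of boundary values, and attaching the reversed path is a homotopy inverse. So the telescope is equivalent to $\Gamma(M;\delta)$. \qed

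\subsection{Proof of Corollary \ref{cor:ball}}

We have $\Gamma(D^4;D^2)\simeq\Omega^4\cS(\R^4)$. The orientation cover of $\gamma^\perp\cong\gamma$ over $\Lambda(\R^4)$ is $S^1\times S^2$, with deck transformation $(-1,-1)$. Its anti-invariant rational cohomology has rank one in degrees $2$ and $3$ and vanishes otherwise. So the simply-connected space $\cS(\R^4)$ has the rational homology of $S^4\vee S^5$, and it is rationally equivalent to this wedge by the Hurewicz theorem. The rational cohomology of $\Omega_0^4(S^4\vee S^5)$ is free, and its generators of degree $k\geq1$ are dual to the degree $k+3$ part of the free graded Lie algebra on generators of degrees $3$ and $4$.

The homology of $\Omega_0^4\cS(\R^4)$ is finitely generated in each degree, so up to degree $k$ it is reached by a compact family in the component of a finite stabilisation of $D^2$. Rescale this family and insert it in a Darboux ball on a Lagrangian torus in $\R^4$. On section spaces the insertion is an equivalence, which gives the last statement. \qed

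\section{Surgery}\label{sec:surgery}

It remains to prove Proposition \ref{prop:surgery}. The move is the one of \cite{GRW2,CRW}, which draws a tube in from the end of the tail. We have to follow its effect on formal structures and on the complement.

\subsection{The local move}

Let $u$ be the last coordinate of $\R^3\times\R$ and let $o\subset\inte D^3$ be a two-component unlink. We define a path $R_\sigma$, $\sigma\in[0,1]$, of surfaces in $\inte D^3\times\R$, all equal to $o\times(-\infty,0]$ where $u\le0$. In $R_0$ the two cylinders are capped by discs in $u<1$. As $\sigma$ grows to $\frac12$ the caps move up to infinity, leaving $o\times\R$. Then a saddle merging the two cylinders into one comes down from infinity, and stops in $u<1$. We note three properties.

\begin{itemize}
\item[(R1)] On every $R_\sigma$ the function $u$ is Morse and has no minima.
\item[(R2)] For any ambient form, a formal structure on $R_0$ extends along the path, constantly where $u\le-1$. Indeed, up to homotopy the total space of the path is obtained from $R_0$ and the constant part by attaching one $1$-cell. The same then holds over a disc of parameters.
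\item[(R3)] $R_1$ arises from $R_0$ by joining the two caps with a tube and pushing a disc of that tube up to infinity.
\end{itemize}

\subsection{The global move}

Suppose given a family $W_x$ over $D^k$ and a lift to $|D_\bullet(X)|$ over $S^{k-1}$. Up to homotopy, a lift is a finite partition of unity indexed by real numbers, such that the numbers whose support contains $x$ form a simplex over $W_x$.

Make the family radially constant near $S^{k-1}$, thicken these supports radially, and use Sard's theorem in the interior. This gives finitely many compact sets $P_j$ whose interiors cover $D^k$, and disjoint short compact intervals $I_j$ of regular values over $P_j$. Those $I_j$ for which $P_j$ meets $S^{k-1}$ are centred at the given numbers. Put $O_x=\bigcup_{x\in P_j}I_j$. Call a surface \emph{good at $x$} if every finite set of its regular values in $O_x$ forms a simplex. Then $W_x$ is good at $x$ for $x\in S^{k-1}$.

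It suffices to find a homotopy $W_{x,\tau}$ which is good at $x$ whenever $x\in S^{k-1}$ or $\tau=1$. For then Sard's theorem and a partition of unity extend the lift over $S^{k-1}\times[0,1]\cup D^k\times\{1\}$, using values in $O_x$. Choose a height $H$ above all the $I_j$. Restriction to $h<H$ is a weak equivalence on $\Psi(X)$, and on the spaces of simplices with given levels below $H$. So we need only construct the homotopy in $h<H$.

\begin{definition}
A \emph{surgery datum} at $x$ is a finite disjoint union of T-shaped trees in $\inte X$, each made of a \emph{bar} and a \emph{stem}, such that:
\begin{enumerate}
\item each bar lies below $H$, misses $h^{-1}(O_x)$, and meets $W_x$ exactly in its ends, non-tangentially;
\item each stem runs from the middle of its bar to the level $H$, misses $W_x$, and meets a level of $O_x$ only if that level is above the bar, and then once and transversely;
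\item every surface obtained by tubing $W_x$ along all the bars is good at $x$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:data}
There are finitely many open sets $U_\nu$ covering $D^k$, and for each a family of surgery data over a disc containing $U_\nu$, such that the $\nu$th and $\nu'$th data are disjoint over $U_\nu\cap U_{\nu'}$ for $\nu\ne\nu'$.
\end{lemma}

\begin{proof}
First fix $x$. Tubing along an arc changes the fundamental group of the complement by identifying the meridians at its ends, up to sign. In the slab between two consecutive intervals of $O_x$, the fundamental group of the complement of $W_x$ is generated by finitely many conjugates of meridians, because the slab is a ball. Choose bars from a vertical strip of $W_x$ near $\partial N$ to every component, and further bars along the paths defining these generators. After tubing, the surface in the slab is connected and the group is generated by a meridian of the strip, so the slab is taut.

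If $X=M^+$, we must also treat the part below the first interval. Choose bars there which connect the surface, and one bar along each member of a finite generating set of the fundamental group of the complement. Tubing makes this part taut. Thus (3) holds. The bars can be made disjoint, and stems exist, by general position.

For $y$ near $x$ we have $O_y\subset O_x$, so the datum extends over a neighbourhood of $x$ by isotopy extension. We obtain data over finitely many closed discs whose interiors cover $D^k$.

Take $k+1$ copies of the datum over each disc and perturb all copies generically. Two copies meet in codimension $2$ in the parameter, whether along their edges in $X$ or at their ends in $W_x$. For pairs of copies which form the edges of a forest, these conditions are independent. If all $k+1$ copies over one disc met other copies at the same $x$, there would be such a forest with at least $(k+1)/2$ edges. That has codimension greater than $k$, so it does not occur. For each copy $\nu$, let $U_\nu$ be the set of interior points of its disc at which it meets no other copy. These open sets cover $D^k$.
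\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surgery}]
Choose smooth functions $\sigma_\nu\colon D^k\to[0,1]$, compactly supported in $U_\nu$, with $\max_\nu\sigma_\nu=1$. Thicken each tree to a family of embeddings $e\colon\R^3\times\R\to\{h<H\}$ with $e^{-1}(W_x)=R_0$. We ask that the bar correspond to the tube in (R3), that $h\circ e\to H$ as $u\to\infty$, and that $h\circ e$ take values in $O_x$ only where $u>1$ and it is an increasing function of $u$ alone. By Lemma \ref{lem:data}, thin enough thickenings are disjoint where the supports of the $\sigma_\nu$ overlap.

Define $W_{x,\tau}$ by replacing $R_0$ with $R_{\tau\sigma_\nu(x)}$ in every thickened tree of the $\nu$th datum, with the formal structure from (R2). The sets $e(D^3\times[-1,\infty))$ are closed in $\{h<H\}$, so this is a family of formal Lagrangians.

Let $G$ be the region between two regular values of $W_{x,\tau}$ in $O_x$, or the region below one of them if $X=M^+$. Each $e(D^3\times[-1,\infty))$ which meets $G$ does so in a column, which either crosses $G$ or starts inside it. The columns are neighbourhoods of trees. Removing them takes some discs out of $W_x\cap G$, and changes neither the fundamental group of its complement nor that of the complement in the incoming level. By (R1), the part of $W_{x,\tau}$ in a column is connected to the bottom of the column, and the fundamental group of its complement is generated there. By van Kampen's theorem, restoring the columns therefore adds only components and generators that come from the incoming level. Hence $W_{x,\tau}\cap G$ is taut if $W_x\cap G$ is. In particular $W_{x,\tau}$ is good at $x$ for $x\in S^{k-1}$.

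For $\tau=1$ and arbitrary $x$, choose $\nu$ with $\sigma_\nu(x)=1$. Let $W'$ be $W_x$ tubed along the bars of the $\nu$th datum; it is good at $x$. By (R3), $W_{x,1}$ is obtained from $W'$ by replacements of the same kind, in columns and without minima. The previous paragraph, with $W'$ in place of $W_x$, shows that $W_{x,1}$ is good at $x$.
\end{proof}

\end{document}
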